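\documentclass[12pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\BL}{\mathbb L}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CR}{\mathcal R}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\newcommand{\CU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
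\newcommand{\fm}{\mathfrak m}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Center manifolds]{Center Manifolds for Water Waves and a Class of Quasilinear PDE\MakeLowercase{s}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shatah and Zeng constructed local invariant manifolds for quasilinear PDEs with energy estimates, given an exponential dichotomy with rates $\omega_-<\omega_+$ whose signs force the solutions on the manifold to decay. We remove the sign condition. Both manifolds exist whenever $\omega_-<\omega_+$, and they have the smoothness allowed by the classical gap condition. For unstable capillary waves this gives center-stable, center-unstable, and center manifolds which are $C^m$ submanifolds of the Sobolev phase space itself. We also treat water waves without surface tension. Every spectrally unstable smooth Stokes wave or plane solitary wave has stable and unstable manifolds and is nonlinearly unstable. The solutions which remain near it lie on a $C^1$ manifold of positive finite codimension.
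\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to construct invariant manifolds of center type for quasilinear PDEs without smoothing, and to apply them to irrotational water waves with or without surface tension.

Let $u=0$ be an equilibrium of
\be\label{E:DE}
u_t=F(u).
\ee
Suppose that the phase space splits as $X_+\oplus X_-$ and that the linearized flow is $O(e^{\omega_+t})$ on $X_+$ for $t\le0$ and $O(e^{\omega_-t})$ on $X_-$ for $t\ge0$, where $\omega_-<\omega_+$. For ODEs and semilinear PDEs, $X_\pm$ is tangent to a locally invariant manifold $W^\pm$, whatever the signs of $\omega_\pm$; see \cite{BJ89,CL88}. If $\omega_-<0$, then $W^-$ is a stable manifold. If $\omega_-\ge0$, it is a center-stable or pseudo-stable manifold, and it contains all the solutions which stay near the equilibrium in forward time.

Much less is known when the nonlinearity loses derivatives and the linear flow does not smooth. Renardy \cite{Re92} obtained center manifolds for hyperbolic equations with finitely many critical modes. Unstable manifolds of the Euler equations were found in Lagrangian coordinates in \cite{LZ13,LWZ26}. Shatah and Zeng \cite{SZ26} proved a general theorem based on energy estimates and applied it to water waves with surface tension. It gives $W^-$ if $\omega_-<\min\{0,\omega_+\}$ and $W^+$ if $\omega_+>\max\{0,\omega_-\}$. Independently, Shao and Yang \cite{SY26} constructed stable and unstable manifolds for the capillary jet, even without a spectral gap. They also found a center invariant \emph{set}, and left open whether it is a manifold.

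The obstacle is the following. When $\omega_-\ge0$, solutions on $W^-$ may leave every small ball, so the equation has to be modified outside such a ball. The modification must keep solutions small in the space $X^n$ of the a priori estimates. But differences of solutions can only be estimated in $X^{n-1}$, and the usual cut-off $\chi(|u|_{X^n}/\delta)$ is not even continuous in that norm.

\medskip\noindent{\bf Main general results.}
{\it Assume the hypotheses (D.1)--(D.4) of \cite{SZ26}, or only (A.1)--(A.3) of Subsection \ref{SS:NL}, and let $\omega_-<\omega_+$ have any signs.
\begin{enumerate}
\item There are locally invariant manifolds $W^\pm$ tangent to $X^n_\pm$. They are graphs over balls of $X^n_\pm$ and are Lipschitz in the norm of $X^{n-1}$.
\item If $\omega_+>0$, every solution which stays small in $X^n$ for all $t\ge0$ lies on $W^-$.
\item If $F$ is smooth, $n\ge m+2$, and $(m+\alpha)\max\{\omega_-,0\}<\omega_+$ or $\omega_-<0$, then $W^-$ is $C^{m,\alpha}$ with a loss of derivatives. There is no loss if $\dim X_+<\infty$.
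\end{enumerate}
Statements (2) and (3) have counterparts for $W^+$.}

\medskip
The precise statements are Theorems \ref{T:model}, \ref{T:smooth}, and \ref{T:NL}. Subsection \ref{SS:ex} shows that the gap condition in (3) cannot be relaxed to an equality. It also disproves the natural stronger statement in which the dichotomy is assumed only at the equilibrium and the energy estimate has an arbitrary rate.

For water waves with surface tension, Theorem \ref{T:cap} gives center-stable, center-unstable, and center manifolds of any finite smoothness, in sufficiently regular Sobolev spaces, at every unstable wave covered by \cite{SZ26}. Without surface tension, the Hessian of the energy at a traveling wave has infinitely many negative directions, and the Hamiltonian theorem of \cite{SZ26} does not apply. Theorem \ref{T:grav} treats this case. It covers smooth Stokes waves of any amplitude and depth and plane solitary waves, with perturbations that may depend periodically on transverse variables. Small Stokes waves are known to be spectrally unstable in many regimes \cite{BM95,NS23,BMV22,CNS25}. The only nonlinear instability theorem for them that we know of is that of Chen and Su \cite{CS23}, for small amplitude, infinite depth, and two dimensions. Corollary \ref{C:inst} derives nonlinear instability from any unstable eigenvalue.

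Two restrictions remain for gravity waves. If the profile depends on more than one variable, we assume that the surface flow has zero Lyapunov exponents. Also, we do not exclude that unstable eigenvalues approach the imaginary axis at infinity. If they do, our manifolds correspond to cutting the spectrum at $|\Re z|=\lambda$, where $\lambda>0$ can be arbitrarily small.

Our method leaves the quasilinear terms untouched. We add to \eqref{E:DE} the term $-Ku_-+KR(u_-)$, where $R$ is the identity on a small ball of $X^n$, has small range in $X^n$, and is $(1+\ep)$-Lipschitz in \emph{every} $X^r$ with $0\le r\le n$. For the a priori estimate, this term is a strong damping plus a small force, so solutions stay small. For differences, the Lipschitz bound shows that it does not increase the growth rate by more than $O(\ep)$, so the gap survives. The Lyapunov--Perron iteration with state-dependent evolution operators is taken from \cite{SZ26}. The map $R$ is a relative of Kostianko's cut-off in Fourier space for inertial manifolds \cite{Ko18}; see also \cite{MS88}. The weighted spaces in the smoothness proof are classical \cite{VG87}.

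\medskip\noindent{\bf Notations.}
$X^r(\rho)$ is the open ball of radius $\rho$ about $0$, $\BL$ denotes bounded operators, and $D$ is the Fr\'echet derivative. The projections onto $X_\pm$ are $\Pi_\pm$, and $u_\pm=\Pi_\pm u$. A solution in $X^n$ belongs to $C_t^0X^n\cap C^1_tX^{n-1}$.

\section{Local invariant manifolds}

We first treat a model quasilinear equation and then reduce more general equations to it. We discuss $W^-$, since $W^+$ is obtained by reversing time.

\subsection{Invariant manifolds of a model quasilinear PDE}

Let $n\ge1$ be an integer and let $X^n_\pm\subset X^0_\pm$ be real Hilbert spaces, densely and continuously embedded. After multiplying the norm of $X^n_\pm$ by a constant, we have $|u|_n=|\Lambda^nu|_0$ for a self-adjoint $\Lambda\ge1$ on $X^0_\pm$. Let $X^r_\pm=Dom(\Lambda^r)$ and $|u|_r=|\Lambda^ru|_0$. These are the complex interpolation spaces between $X^0_\pm$ and $X^n_\pm$. We give $X^r=X^r_+\oplus X^r_-$ the maximum of the two norms. Consider
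\be\label{E:model}
u_t=F(u)=A(u)u+f(u),\qquad A(u)=A_+(u)\oplus A_-(u).
\ee
A \emph{$\rho$-path} is a map $u:[0,\infty)\to X^n$ with $|u(t)|_n\le\rho$ and $|u(t)-u(s)|_{n-1}\le\rho|t-s|$. In the following assumptions $u,u'\in X^n(\rho)$, $\rho$ is small, and $o(1)$ tends to $0$ with $\rho$.
\begin{enumerate}
\item[(H.1)] For $r=1,n$, we have $A(u)\in\BL(X^r,X^{r-1})$ and $|A(u)-A(u')|_{\BL(X^r,X^{r-1})}\le C|u-u'|_{n-1}$.
\item[(H.2)] $|f(u)|_n\le o(1)|u|_n$ and $|f(u)-f(u')|_{n-1}\le o(1)|u-u'|_{n-1}$.
\item[(H.3)] For each $\ep>0$ there is $\rho>0$ such that, along every $\rho$-path, $A_\pm(u(t))$ generates evolution operators $U_\pm(t,s)$ for $\mp(t-s)\ge0$. They are strongly continuous on $X^r_\pm$ for $r=0,n$ and satisfy
\be\label{E:U}
|U_\pm(t,s)|_{\BL(X^r_\pm)}\le(1+\ep)e^{\omega_\pm(t-s)+\ep|t-s|}.
\ee
\end{enumerate}
Here ``generates'' includes $\p_tUz=A(u(t))Uz$ and $\p_sUz=-UA(u(s))z$ in $X^0$ for $z\in X^1$. By interpolation, \eqref{E:U} and the strong continuity hold for all $r\in[0,n]$. The initial value problem for \eqref{E:model} need not be well-posed.

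\begin{theorem}\label{T:model}
Assume (H.1)--(H.3). Let $\omega_-<\mu<\nu<\omega_+$, with $\mu<0$ if $\omega_-<0$, and put $\beta=\min\{\mu,0\}$. There is $C$ such that for every small $\delta>0$ there is a map $q:X^n_-(\delta)\to X^n_+(\delta)$ whose graph $W^-$ has the following properties.
\begin{enumerate}
\item $q(0)=0$ and $|q(\xi)|_n=o(|\xi|_n)$ as $\xi\to0$. The map $q$ is Lipschitz for $|\cdot|_{n-1}$, with a constant that tends to $0$ with $\delta$.
\item Each $u_0\in W^-$ is the initial value of a solution $u(t)\in W^-$, $0\le t<T$, with $|u(t)|_n\le Ce^{\mu t}|u_0|_n$. Either $T=\infty$, or $|u_-(t)|_n\to\delta$ as $t\to T$.
\item If a solution lies in $X^n(\delta)$ on $[0,T]$ and $u(T)\in W^-$, then $u([0,T])\subset W^-$.
\item Every solution which lies in $X^n(\delta)$ on $[0,T]$ satisfies
\[
|u_+(0)-q(u_-(0))|_{n-1}\le Ce^{-\nu T}\big(|u(T)|_{n-1}+\delta e^{\beta T}\big).
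\]
In particular, if it stays in $X^n(\delta)$ for all $t\ge0$ and $|u(t)|_{n-1}=o(e^{\nu t})$, then it lies on $W^-$. The last condition is automatic if $\nu>0$.
\end{enumerate}
\end{theorem}

We begin with the truncation.

\begin{lemma}\label{L:R}
For each $\ep>0$ there is $C_\ep$ such that for each $\delta>0$ there is $R:X^0_-\to X^n_-$ with the following properties.
\begin{enumerate}
\item $R(u)=u$ if $|u|_n\le\delta$, and $|R(u)|_n\le\min\{|u|_n,C_\ep\delta\}$ for all $u$.
\item $|DR(u)z|_r\le(1+\ep)|z|_r$ and $|R(u)-R(u')|_r\le(1+\ep)|u-u'|_r$ for $0\le r\le n$.
\item If $i_1,\dots,i_l\ge1$ and $i=i_1+\dots+i_l\le n$, then
\[
|D^lR(u)(z_1,\dots,z_l)|_{n-i}\le C_{\ep,\delta}\textstyle\prod_k|z_k|_{n-i_k}.
\]
\end{enumerate}
The derivatives are taken in each dyadic spectral component of $\Lambda$, where $R$ is smooth.
\end{lemma}

\begin{proof}
Let $P_j=1_{[2^j,2^{j+1})}(\Lambda)$ and $P_{\le j}=P_0+\dots+P_j$. For large $L$, choose a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$, $\chi=0$ on $[e^L,\infty)$, and $|s\chi'(s)|\le2/L$. Define
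\[
R(u)=\sum_{j\ge0}\chi(s_j)P_ju,\qquad s_j=\delta^{-2}|P_{\le j}u|_n^2,\quad s_{-1}=0.
\]
Since $s_j$ is nondecreasing, $\sum_{s_j\le e^L}|P_ju|_n^2\le e^L\delta^2$. This gives (1). Next,
\[
DR(u)z=\sum_j\chi(s_j)P_jz+\sum_j2\delta^{-2}\chi'(s_j)\,(P_{\le j}u,P_{\le j}z)_n\,P_ju.
\]
The first sum has norm at most $|z|_r$. For the second we use
\be\label{E:Bern}
|P_{\le j}z|_n\le2^{(j+1)(n-r)}|z|_r,\qquad|P_ju|_r\le2^{-j(n-r)}|P_ju|_n,
\ee
and $|P_ju|_n^2=\delta^2(s_j-s_{j-1})$. Its $j$-th term vanishes unless $1\le s_j\le e^L$, and has $X^r$ norm at most
\[
2^{n+2}L^{-1}(1-s_{j-1}/s_j)^{1/2}|z|_r.
\]
The indices with $1\le s_j\le e^L$ are consecutive. For the first of them $1-s_{j-1}/s_j\le1$, and for the others $1-s_{j-1}/s_j\le\log(s_j/s_{j-1})$. These numbers therefore sum to at most $1+L$. By orthogonality,
\[
|DR(u)z|_r\le\big(1+2^{n+2}L^{-1}\sqrt{1+L}\big)|z|_r.
\]
We take $L$ large and integrate along segments to get (2).

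Finally, every derivative of $u\mapsto\chi(s_j)$ vanishes for $s_j>e^L$, and its value on $(z_1,\dots,z_l)$ is at most $C\prod_k|P_{\le j}z_k|_n$. By the Leibniz rule and \eqref{E:Bern}, the $X^{n-i}$ norm of $P_jD^lR(u)(z_1,\dots,z_l)$ is at most
\[
C\,1_{s_j\le e^L}|P_ju|_n\prod_k|z_k|_{n-i_k}+C\sum_k|P_jz_k|_{n-i_k}\prod_{k'\ne k}|z_{k'}|_{n-i_{k'}}.
\]
Square summation in $j$ gives (3).
\end{proof}

Put $K=0$ if $\omega_-<0$, and $K=\omega_-+1$ otherwise. In both cases $\omega_--K<\beta$. Since $\mu>\omega_-$, we can fix $\theta\in(0,1)$ and $\ep>0$ with
\be\label{E:par}
\ep<\min\{1,\,K+\beta-\omega_-,\,\omega_+-\nu\},\qquad(1+\ep)^2K<\theta(K+\mu-\omega_--\ep).
\ee
With $R$ from Lemma \ref{L:R}, consider the modified equation
\be\label{E:mod}
u_t=\wt F(u)=(A(u)-K\Pi_-)u+N(u),\qquad N(u)=f(u)+KR(u_-).
\ee
It agrees with \eqref{E:model} where $|u_-|_n\le\delta$. In the rest of this subsection, $o(1)$ tends to $0$ with $\delta$.

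Let $\|z\|_{r,\kappa}=\sup_{t\ge0}e^{-\kappa t}|z(t)|_r$. Given a path $u$ as in (H.3), define $\CG=\CG_u(\xi,g)$ by
\begin{align*}
\CG_-(t)&=e^{-Kt}U_-(t,0)\xi+\int_0^te^{-K(t-s)}U_-(t,s)g_-(s)\,ds,\\
\CG_+(t)&=-\int_t^\infty U_+(t,s)g_+(s)\,ds.
\end{align*}
For $\beta\le\kappa\le\nu$ and $0\le r\le n$, \eqref{E:U} gives
\be\label{E:G1}
\|\CG_-\|_{r,\kappa}\le2|\xi|_r+\frac{1+\ep}{K+\kappa-\omega_--\ep}\|g_-\|_{r,\kappa},\qquad\|\CG_+\|_{r,\kappa}\le C\|g_+\|_{r,\kappa}.
\ee
Say that $g$ is \emph{dominated by $z$ in $X^r$} if
\[
|g_-(t)|_r\le\big((1+\ep)K+o(1)\big)|z(t)|_r,\qquad|g_+(t)|_r\le o(1)|z(t)|_r.
\]
In that case \eqref{E:par} and \eqref{E:G1} imply, for small $\delta$,
\be\label{E:G2}
\|\CG_u(\xi,g)\|_{r,\kappa}\le2|\xi|_r+\theta\|z\|_{r,\kappa},\qquad\mu\le\kappa\le\nu.
\ee

\begin{lemma}\label{L:LP}
There are $M\ge1$ and $C$ such that, for small $\delta$ and $|\xi|_n\le3\delta$, \eqref{E:mod} has a solution $u^\xi$ on $[0,\infty)$ with $u^\xi_-(0)=\xi$ and
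\be\label{E:LP1}
\|u^\xi\|_{n,\beta}\le M\delta,\qquad\|u^\xi\|_{n,\mu}\le C|\xi|_n,\qquad\|u^\xi-u^{\xi'}\|_{n-1,\mu}\le C|\xi-\xi'|_{n-1}.
\ee
Any solution $u$ of \eqref{E:mod} on $[0,T]$ with $u_-(0)=\xi$ and $|u(t)|_n\le M\delta$ satisfies
\be\label{E:LP2}
|u(t)-u^\xi(t)|_{n-1}\le Ce^{\nu(t-T)}\big(|u(T)|_{n-1}+\delta e^{\beta T}\big),\qquad0\le t\le T.
\ee
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the set of paths with $\|u\|_{n,\beta}\le M\delta$ which are $M_1\delta$-Lipschitz in $X^{n-1}$. The constants $M,M_1$ will not depend on $\delta$, so (H.3) applies for small $\delta$. Closed balls of $X^n$ are closed in $X^{n-1}$, and $\beta\le\mu$. Hence $\mathcal P$ is complete for $\|\cdot\|_{n-1,\mu}$. Put $\CT_\xi u=\CG_u(\xi,N(u))$.

The function $N(u(t))$ is continuous in $X^{n-1}$ and bounded in $X^n$. It is thus weakly continuous, and so measurable, in $X^n$. It follows that $\CT_\xi u\in C^0_tX^n\cap C^1_tX^{n-1}$ and that it solves $z_t=(A(u)-K\Pi_-)z+N(u)$. Since either $K=0$ or $\beta=0$, Lemma \ref{L:R}(1) and \eqref{E:G1} give
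\[
\|\CT_\xi u\|_{n,\beta}\le6\delta+CKC_\ep\delta+o(1)M\delta.
\]
We take $M=7+CKC_\ep$. The equation then bounds $|\p_t\CT_\xi u|_{n-1}$ by a multiple of $M\delta$, which fixes $M_1$. So $\CT_\xi$ maps $\mathcal P$ into itself.

The difference $z=\CT_\xi u-\CT_{\xi'}u'$ solves $z_t=(A(u)-K\Pi_-)z+g$ with
\[
g=(A(u)-A(u'))\CT_{\xi'}u'+N(u)-N(u').
\]
As $z=O(e^{\beta t})$, Duhamel's formula gives $z=\CG_u(\xi-\xi',g)$. By (H.1), (H.2), and Lemma \ref{L:R}(2), $g$ is dominated by $u-u'$ in $X^{n-1}$. Thus \eqref{E:G2} shows that $\CT_\xi$ is a contraction, and that its fixed point $u^\xi$ satisfies the third estimate in \eqref{E:LP1}. The second follows from \eqref{E:G2} because $N(u^\xi)$ is dominated by $u^\xi$ in $X^n$.

For \eqref{E:LP2}, let $z=u-u^\xi$ and $g=(A(u)-A(u^\xi))u+N(u)-N(u^\xi)$ on $[0,T]$, and extend both by zero. Then $g$ is dominated by $z$ in $X^{n-1}$, and
\[
z(t)=\CG_{u^\xi}(0,g)(t)+U_+(t,T)z_+(T),\qquad0\le t\le T.
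\]
Hence $\|z\|_{n-1,\nu}\le\theta\|z\|_{n-1,\nu}+2e^{-\nu T}|z(T)|_{n-1}$, which gives \eqref{E:LP2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:model}]
Define
\[
q(\xi)=u^\xi_+(0)=-\int_0^\infty U_+(0,s)f_+(u^\xi(s))\,ds.
\]
By \eqref{E:G1} and \eqref{E:LP1}, $|q(\xi)|_n\le o(1)|\xi|_n$ and $|q(\xi)-q(\xi')|_{n-1}\le o(1)|\xi-\xi'|_{n-1}$. For fixed $\delta$ and $s$ we have $|f(u^\xi(s))|_n=o(|\xi|_n)$ as $\xi\to0$. Dominated convergence completes the proof of (1). Statement (4) is \eqref{E:LP2} at $t=0$.

Letting $T\to\infty$ in \eqref{E:LP2}, we see that $u^\xi$ is the only solution of \eqref{E:mod} with $u_-(0)=\xi$ which is bounded by $M\delta$ in $X^n$ and is $O(e^{\beta t})$. This applies to forward time translates of $u^\xi$. Hence $u^\xi(t)\in W^-$ as long as $|u^\xi_-(t)|_n<\delta$, and up to that time $u^\xi$ solves \eqref{E:model}. This is (2). For (3), continue $u$ beyond $T$ by $u^{u_-(T)}(t-T)$ and apply the same uniqueness to the translates of the continued solution.
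\end{proof}

\subsubsection{Smoothness}
Let $1\le m\le n-1$. We add the following assumption.
\begin{enumerate}
\item[(H.4)] For each integer $r\in[n-m-1,n-1]$, $F$ is $C^{m+1}$ from a neighborhood of $0$ in $X^{r+1}$ to $X^r$, and $|(DF(u)-A(u))z|_r\le o(1)|z|_r$ for $u\in X^n(\rho)$ and $z\in X^n$.
\end{enumerate}

\begin{theorem}\label{T:smooth}
In Theorem \ref{T:model}, assume also (H.4). If $0<\alpha\le1$ and either $\mu<0$ or $(m+\alpha)\mu\le\nu$, then $q\in C^{m,\alpha}(X^n_-(\delta),X^{n-m-1}_+)$ for small $\delta$. If $\dim X_+<\infty$, then $W^-$ is a $C^{m,\alpha}$ submanifold of $X^n$.
\end{theorem}

Such $\mu$ and $\nu$ exist exactly when $\omega_-<0$ or $(m+\alpha)\omega_-<\omega_+$.

\begin{proof}
Constants may now depend on $\delta$. For $j\ge1$ put $\mu_j=\max\{\mu,j\mu\}$. This is affine in $j$, $\mu_i+\mu_j\le\mu_{i+j}$, and $\mu_j\in[\mu,\nu]$ for $j\le m+\alpha$. Let $|\xi|_n,|\xi+\eta|_n\le3\delta$, $u=u^\xi$, and $z=u^{\xi+\eta}-u$. Say that a function $y(t)$ has \emph{weight} $j$ if
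\[
|y(t)|_{n-j}\le C|\eta|_n^je^{\mu_jt}.
\]
By \eqref{E:LP1}, $z$ has weight $1$. By (H.4) and Lemma \ref{L:R}(3), at points of the segment from $u(t)$ to $u(t)+z(t)$,
\be\label{E:wt}
\text{$D^l\wt F(y_1,\dots,y_l)$ has weight $i_1+\dots+i_l$ if $y_k$ has weight $i_k\ge1$,}
\ee
provided $l\ge2$ and $i_1+\dots+i_l\le m+1$. For the part $F$ we use here that each $i_k$ is at most the total weight minus one.

Let $\mathsf B(t)=DF(u)-A(u)+KDR(u_-)\Pi_-$. Then $\mathsf By$ is dominated by $y$ in $X^r$ for the integers $r\in[n-m-1,n-1]$. By \eqref{E:G2}, the equation $y=\CG_u(\eta,\mathsf By+g)$ has a unique solution $y=\CS(\eta,g)$ with
\[
\|y\|_{r,\kappa}\le C(|\eta|_r+\|g\|_{r,\kappa}),\qquad\mu\le\kappa\le\nu.
\]
By uniqueness in the largest of these spaces, $\CS$ does not depend on $(r,\kappa)$. We have $z=\CS(\eta,e_1)$, where $e_1=\wt F(u+z)-\wt F(u)-D\wt F(u)z$ has both weight $1$ and weight $2$.

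Define $z_1=\CS(\eta,0)$ and, for $2\le j\le m$,
\[
g_j=\sum_{l=2}^j\frac1{l!}\sum_{i_1+\dots+i_l=j}D^l\wt F(u)(z_{i_1},\dots,z_{i_l}),\qquad z_j=\CS(0,g_j),\qquad e_j=e_{j-1}-g_j.
\]
By induction, $g_j$ and $z_j$ have weight $j$ and are homogeneous polynomials of degree $j$ in $\eta$. Put $r_0=z$ and $r_j=z-z_1-\dots-z_j=\CS(0,e_j)$.

We claim that $e_j$ has weight $j+1$ for $j\le m$. Suppose this is known for smaller indices, so that $r_i$ has weight $i+1$ for $i<j$. By Taylor's formula and \eqref{E:wt}, $e_1$ equals $\sum_{l=2}^jD^l\wt F(u)(z,\dots,z)/l!$ up to a term of weight $j+1$. In each summand, expand the arguments one after another as $z=z_1+\dots+z_i+r_i$. Choose $i$ so that the term containing $r_i$ has total weight $j+1$, counting each unexpanded $z$ with weight $1$. The terms without a remainder add up to $g_2+\dots+g_j$, and the others have weight $j+1$. This proves the claim.

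Thus $e_m$ has weight $m+1$. It also has weight $m$, as noted above if $m=1$, and because $e_m=e_{m-1}-g_m$ otherwise. The geometric mean of these bounds is $\|e_m\|_{n-m-1,\mu_{m+\alpha}}\le C|\eta|_n^{m+\alpha}$, and $r_m$ obeys the same estimate. At $t=0$ we obtain polynomials $Q_\xi$ of degree at most $m$, with uniformly bounded coefficients, such that
\[
|q(\xi+\eta)-Q_\xi(\eta)|_{n-m-1}\le C|\eta|_n^{m+\alpha}.
\]
For $\xi,\xi'\in X^n_-(\delta)$, the polynomials $Q_\xi(\xi'-\xi+\cdot)$ and $Q_{\xi'}$ therefore differ by $O(|\xi'-\xi|_n^{m+\alpha})$ on the ball of radius $|\xi'-\xi|_n$. So their coefficients of degree $j$ differ by $O(|\xi'-\xi|_n^{m+\alpha-j})$. This says that the coefficients of $Q_\xi$ are the Taylor coefficients of $q$ and that $D^mq$ is $\alpha$-H\"older. If $\dim X_+<\infty$, all norms on $X_+$ are equivalent.
\end{proof}

\subsection{Invariant manifolds of a class of nonlinear PDEs}\label{SS:NL}

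Let $n\ge2$ and let $X^r=X^r_+\oplus X^r_-$, $r=0,\dots,n$, be densely nested Hilbert spaces. Consider \eqref{E:DE} with $F(0)=0$ and $\CA=DF$. Write $\CA_\pm$ for the diagonal blocks of $\CA$ and $\CA_{\rm off}$ for its off-diagonal part. We assume the following near $u=0$.
\begin{enumerate}
\item[(A.1)] $\CA$ is $C^1$ from $X^{n-1}$ to $\BL(X^r,X^{r-1})$ for $1\le r\le n-1$, and from $X^n$ to $\BL(X^n,X^{n-1})$.
\item[(A.2)] $\CA_{\rm off}(0)=0$. Also $\CA_{\rm off}$ is $C^1$ from $X^{n-1}$ to $\BL(X^r)$ for $0\le r\le n-2$, and from $X^n$ to $\BL(X^{n-1})$.
\item[(A.3)] There are equivalent inner products $\CL_\pm(u)$ on $X^0_\pm$, of class $C^1$ in $u\in X^{n-1}$, with
\[
\mp\langle\CL_\pm(u)z,(\CA_\pm(u)-\omega_\pm)z\rangle\le0,\qquad z\in X^1_\pm.
\]
For some $\gamma_+<\omega_+$ and $\gamma_->\omega_-$, the maps $\CA_\pm(0)-\gamma_\pm:X^r_\pm\to X^{r-1}_\pm$ are isomorphisms for $1\le r\le n$.
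\end{enumerate}
Hypotheses (D.1)--(D.4) of \cite{SZ26} imply these, after $\omega_\pm$ are moved toward each other by an arbitrarily small amount. Indeed, (A.1) and (A.2) are contained in (D.1) and (D.3). For (A.3) one gives the three triangular blocks of $X_\pm$ the weights $\tau^2,1,\tau^{-2}$ with $\tau$ small, as in \cite[Lemma 2.6]{SZ26}. Note that (A.2) asks for one derivative less than (D.3).

Following \cite{SZ26}, let $\Omega=\gamma_+\Pi_++\gamma_-\Pi_-$ and $v=\CB(u)=F(u)-\Omega u$. This is a local $C^2$ diffeomorphism from $X^n$ to $X^{n-1}$ and from $X^{n-1}$ to $X^{n-2}$, and $D\CB(0)$ preserves the splitting.

\begin{theorem}\label{T:NL}
Assume (A.1)--(A.3) and $\omega_-<\omega_+$.
\begin{enumerate}
\item The equation for $v$ and its time reversal satisfy (H.1)--(H.3), with $n-1$ in place of $n$. Hence \eqref{E:DE} has locally invariant manifolds $W^\pm$ with the properties in Theorem \ref{T:model} in the chart $\CB$. Near $0$, $W^\pm$ is also the graph of a map $X^n_\pm\to X^n_\mp$ which is $o(|u_\pm|_n)$ and is Lipschitz in $X^{n-1}$.
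\item If $n\ge m+2$ and $F$ is $C^{m+2}$ near $0$ from $X^{r+1}$ to $X^r$ for $n-m-2\le r\le n-1$, then (H.4) holds too, and Theorem \ref{T:smooth} applies in the chart $\CB$.
\end{enumerate}
\end{theorem}

\begin{proof}
The assumptions are symmetric under time reversal. Put $k=n-1$ and $u=\CB^{-1}(v)$. Then $v_t=(\CA(u)-\Omega)F(u)=A(v)v+f(v)$, where
\[
A(v)=\CA_+(u)\oplus\CA_-(u),\qquad f(v)=\CA_{\rm off}(u)v+\CA(u)\Omega u-\Omega F(u).
\]
Now (H.1) follows from (A.1). The map $f$ is $C^1$ on both $X^k$ and $X^{k-1}$. We have $f(0)=0$, and $Df(0)=0$ because $\CA(0)$ commutes with $\Omega$. This gives (H.2).

Let $Q_\pm(u)=\CA_\pm(u)-\gamma_\pm$ and $|z|_{r,u}^2=\langle\CL_\pm(u)Q_\pm(u)^rz,Q_\pm(u)^rz\rangle$ for $0\le r\le k$. We use Kato's theorem \cite{Ka73} in the form of \cite[Proposition A.1]{SZ26}. Under (A.1) and (A.3), along small paths it gives strongly continuous evolution operators on $X^r_\pm$, $0\le r\le k$, with
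\[
|U_\pm(t,s)z|_{r,u(t)}\le\exp\Big(\omega_\pm(t-s)+C\Big|\int_s^t|u_\tau|_{n-1}\,d\tau\Big|\Big)|z|_{r,u(s)}.
\]
Give $X^0_\pm$ and $X^k_\pm$ the norms $|\cdot|_{0,0}$ and $|\cdot|_{k,0}$. Along a $\rho$-path the moving norms differ from these by a factor $1+O(\rho)$, so (H.3) holds. The spaces $X^r_\pm$ are the domains of the powers of the invertible maximal accretive operator $\pm Q_\pm(0)$. Such an operator has bounded imaginary powers, so these domains form the complex interpolation scale \cite[Chapter 4]{Lu18}. Thus Theorem \ref{T:model} applies.

To return to $u$, write $\CB^{-1}=D\CB(0)^{-1}+b$, where $b(0)=0$ and $Db(0)=0$. The equation $\Pi_-\CB^{-1}(\zeta+q(\zeta))=\xi$ reads
\[
\zeta=D\CB(0)\big(\xi-\Pi_-b(\zeta+q(\zeta))\big).
\]
For small $\xi\in X^n_-$, the right side preserves a small closed ball of $X^{n-1}_-$ and contracts it in the norm of $X^{n-2}$. The fixed point satisfies $|\zeta|_{n-1}\le C|\xi|_n$ and is Lipschitz from $X^{n-1}$ to $X^{n-2}$. This gives the graph in (1), as in \cite[Lemma 2.8]{SZ26}.

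In (2), the vector field $v\mapsto(\CA(u)-\Omega)F(u)$ is $C^{m+1}$ from $X^{r+1}$ to $X^r$ for $k-m-1\le r\le k-1$. Its derivative is
\[
A(v)+\CA_{\rm off}(u)+\big([\CA_{\rm off}(u),\Omega]+D\CA(u)(F(u))\big)(\CA(u)-\Omega)^{-1}.
\]
By (A.1) and (A.2), the terms after $A(v)$ are $O(|u|_n)$ in $\BL(X^r)$ for $0\le r\le k-1$.
\end{proof}

\subsection{Two examples}\label{SS:ex}

The first is classical. If $\omega_+=(m+1)\omega_->0$, the invariant graphs of $x'=\omega_-x$, $y'=\omega_+y+x^{m+1}$ are $y=x^{m+1}(c+\omega_-^{-1}\log x)$ for $x>0$. None is $C^{m,1}$ at $0$.

The second shows that (H.3) cannot be replaced by a dichotomy at $u=0$ together with an energy estimate. Consider
\[
x'=0,\quad a_k'=a_k+(2-kx)b_k,\quad b_k'=-b_k-(2-kx)a_k,\quad y'=y+x\sum_{k\ge1}2^{-k}a_k,
\]
where the sequences have the squared norms $\sum k^{2r}(a_k^2+b_k^2)$. Let $X_+$ be the $y$-axis and $X_-=\{y=0\}$. The system satisfies (H.1), (H.2), and (H.4). For each $x$, the norms of $(a,b)$ grow at most like $e^{|t|}$. At the origin the matrix of each pair $(a_k,b_k)$ is independent of $k$ and has eigenvalues $\pm i\sqrt3$, so the linearized flow has a dichotomy with rates $0$ and $1$.

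However, fix $x=2/k$ and let $a_k=s$ be the only nonzero entry. Then $s'=s$ and $y'=y+c_ks$ with $c_k>0$. A locally invariant graph must satisfy $y=s(c+c_k\log s)$ for small $s>0$. Since $k$ can be arbitrarily large, there is no locally invariant Lipschitz graph over any ball of $X^n_-$ about $0$.

\section{Irrotational water waves}

\subsection{Set-up and main results}

Let $\CU=\mathbb T^{d_1}\times\R^{d_2}$, with arbitrary periods and $d_1+d_2=d-1\ge1$. The fluid occupies $\{-h_0<y<h(t,x)\}$, where $x\in\CU$ and $0<h_0\le\infty$. Let $\Phi$ be the trace of the velocity potential and $G(h)$ the Dirichlet--Neumann operator. In a frame moving with velocity $c$, the pair $w=(h,\Phi)$ solves $w_t=\CF(w)$, that is,
\be\label{E:WW}
\begin{split}
h_t&=c\cdot\nabla h+G(h)\Phi,\\
\Phi_t&=c\cdot\nabla\Phi-gh-\tfrac12|\nabla\Phi|^2+\tfrac12(1+|\nabla h|^2)B^2+\sigma\nabla\cdot\frac{\nabla h}{\sqrt{1+|\nabla h|^2}}.
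\end{split}
\ee
The vertical velocity $B$ and the relative horizontal velocity $V$ at the surface are
\[
B=\frac{G(h)\Phi+\nabla h\cdot\nabla\Phi}{1+|\nabla h|^2},\qquad V=\nabla\Phi-B\nabla h-c.
\]
Let $w_*$ be a smooth equilibrium with $\inf h_*>-h_0$. A star denotes evaluation at $w_*$.

Suppose that the tangent space of the phase space at $w_*$ splits as $E^u\oplus E^c\oplus E^s$, with $E^u$ and $E^s$ finite-dimensional. We say that $w_*$ \emph{has $C^{m,\alpha}$ center manifolds with rate $\lambda>0$} if there are a neighborhood $\CN$ of $w_*$ and $C^{m,\alpha}$ submanifolds $W^{cs}$, $W^{cu}$, $W^c=W^{cs}\cap W^{cu}$ of $\CN$, tangent at $w_*$ to $E^c\oplus E^s$, $E^c\oplus E^u$, $E^c$, such that the following hold.
\begin{enumerate}
\item[(i)] A solution which stays in $\CN$ on $[0,T]$ and meets one of the three manifolds lies on it throughout $[0,T]$.
\item[(ii)] Solutions which stay in $\CN$ for all $t\ge0$, all $t\le0$, or all $t\in\R$ lie on $W^{cs}$, $W^{cu}$, or $W^c$, respectively.
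\item[(iii)] A solution which stays in $\CN$ on $[0,T]$ satisfies
\[
\dist(w(t),W^{cs})\le Ce^{-\lambda(T-t)},\qquad\dist(w(t),W^{cu})\le Ce^{-\lambda t}.
\]
\end{enumerate}
As for ODEs, no uniqueness of these manifolds is asserted.

\medskip\noindent$\bullet$ {\bf Waves with surface tension.}
For $\sigma>0$ we use the phase spaces $X^n$ of \cite[Section 4.1]{SZ26}. Apart from conventions at low frequencies, $X^n=H^{\frac32n+1}\times H^{\frac32n+\frac12}$. We make the assumptions of \cite[Theorem 4.2]{SZ26}: $w_*$ is spectrally unstable, and either $d_2=0$ and $g\ge0$, or $g>0$ and the finite Morse index condition of that theorem holds. By \cite[Proposition 4.1]{SZ26}, which rests on \cite{LZ22}, the spectral subspaces $E^u$ and $E^s$ for $\Re z>0$ and $\Re z<0$ are finite-dimensional, and the linearized flow grows at most polynomially on their invariant complement $E^c$. Let $\lambda_+$ be the least real part of an unstable eigenvalue.

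\begin{theorem}\label{T:cap}
Under these assumptions, let $m\ge1$ and $n>m+1+\frac{d+1}3$ be integers, and let $0<\lambda<\lambda_+$. Then $w_*$ has $C^{m,1}$ center manifolds with rate $\lambda$ in $w_*+X^n$.
\end{theorem}

\noindent$\bullet$ {\bf Gravity waves.}
Now let $\sigma=0$ and $g>0$. We assume that $h_*,\nabla\Phi_*\in H^\infty(\CU)$, and that $h_0<\infty$ if $d_2>0$. Put
\[
\CH^s=H^s\times H^s,\qquad Y^s=H^s\times H^{s+\frac12},\qquad\Gamma(w)=\begin{pmatrix}1&0\\-B&1\end{pmatrix}.
\]
The phase space $\CM^s$ is the usual one for this problem \cite{La13,ABZ14}. It consists of those $w=w_*+u$, $u\in\CH^s$, whose good unknown $u_2-T_Bu_1$ lies in $H^{s+1/2}$, where $T_B$ is the paraproduct. Its manifold structure near $w_*$ is given by the chart \eqref{E:chart} below, with values in $Y^s$. The linearization at $w_*$ is conjugated by $\Gamma_*$ to $\CL_*=\CL(w_*)$, where
\be\label{E:L}
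\CL(w)=\begin{pmatrix}-\nabla\cdot(V\,\cdot)&G(h)\\-\fa&-V\cdot\nabla\end{pmatrix},\qquad\fa=g+V\cdot\nabla B+DB(w)\CF(w).
\ee
The Taylor coefficient $\fa_*$ equals $-\p_yp$ on the surface, where $p$ is the pressure. It has a positive lower bound, by Hopf's lemma for the superharmonic function $p$; see \cite[Chapter 4]{La13}.

We assume that the flow $\varphi_t$ of $V_*$ on $\CU$ satisfies
\be\label{E:Lyap}
\lim_{|t|\to\infty}|t|^{-1}\log\sup_x|D\varphi_t(x)|=0.
\ee
\emph{This is automatic if $w_*$ depends only on $x_1$ and $c=c_1e_1\ne0$}, so for all smooth Stokes waves and plane solitary waves. Indeed, the stream function of the relative velocity is then harmonic and nonconstant. It is constant on the surface, and it is constant on the bottom or grows linearly with depth. By Hopf's lemma the relative velocity does not vanish on the surface. Hence $V_*=V_1(x_1)e_1$ with $\inf|V_1|>0$, and the only nontrivial entry of $D\varphi_t$ is the bounded ratio $V_1(\varphi_t(x))/V_1(x)$.

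\begin{theorem}\label{T:grav}
Let $\sigma=0$ and assume \eqref{E:Lyap}.
\begin{enumerate}
\item For each $\lambda>0$, the spectrum of $\CL_*$ on $Y^s$, $s\ge3$, in $\{|\Re z|\ge\lambda\}$ consists of finitely many eigenvalues of finite multiplicity. They and their generalized eigenfunctions do not depend on $s$.
\end{enumerate}
Fix $\lambda>0$ such that there is spectrum in $\{|\Re z|>\lambda\}$ and none on $\{|\Re z|=\lambda\}$. Let $E^u$ and $E^s$ be the spectral subspaces for $\Re z>\lambda$ and $\Re z<-\lambda$, and let $E^c$ be their invariant complement. Let $(\lambda_c,\lambda_h)$ be the largest interval in $(0,\infty)$ which contains $\lambda$ and no number $|\Re z|$ with $z$ in the spectrum.
\begin{enumerate}
\setcounter{enumi}{1}
\item For $s>8+\frac d2$ there are locally invariant manifolds $W^u,W^s\subset\CM^s$ tangent to $E^u,E^s$. Solutions starting on them near $w_*$ are $O(e^{-\lambda|t|})$-close to $w_*$ in $\CM^s$ as $t\to-\infty$ and $t\to+\infty$, respectively. Every solution with this decay eventually lies on them. Their germs at $w_*$ do not depend on $s$ and are $C^m$ in $\CM^s$ for every $m$.
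\item Let $m\ge1$, $0<\alpha\le1$, $(m+\alpha)\lambda_c<\lambda_h$, and $s>m+7+\frac d2$. Then $w_*$ has $C^{m,\alpha}$ center manifolds with rate $\lambda$ in $\CM^s$.
\end{enumerate}
\end{theorem}

The gap condition in (3) always holds for $m=1$ and small $\alpha$. If only finitely many eigenvalues lie off the imaginary axis, then $\lambda_c=0$ for small $\lambda$, and $m$ is arbitrary.

\begin{corollary}\label{C:inst}
Let $\sigma=0$, assume \eqref{E:Lyap}, and suppose $\CL_*$ has an eigenvalue with positive real part. There are $\theta_0,\lambda>0$ with the following property. For every $s$ and every small $\ep>0$ there is a solution with $|w(0)-w_*|_{\CH^s}\le\ep$ for which, at some time $0<T\le\lambda^{-1}|\log\ep|+C_s$, the $L^2$ distance from $(h,\nabla\Phi)$ to every translate of $(h_*,\nabla\Phi_*)$ is at least $\theta_0$.

Moreover, for $s>8+\frac d2$, all solutions which stay near $w_*$ in $\CM^s$ for $t\ge0$ lie on a $C^1$ submanifold of positive finite codimension.
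\end{corollary}

\subsection{Proof of Theorem \ref{T:cap}}

The following step is common to both theorems.

\begin{lemma}\label{L:center}
Suppose that, in a smooth chart centered at $w_*$, the equation satisfies (H.1)--(H.4) with $X_+=E^u$, $X_-=E^c\oplus E^s$, $\omega_-\ge0$, and $\max\{\lambda,(m+\alpha)\omega_-\}<\omega_+$. Suppose the same for the time-reversed equation, with $E^u$ and $E^s$ interchanged, possibly in another chart. Then $w_*$ has $C^{m,\alpha}$ center manifolds with rate $\lambda$.
\end{lemma}

\begin{proof}
Choose $\mu>\omega_-$ and $\nu\in[\lambda,\omega_+)$ with $(m+\alpha)\mu\le\nu$. Theorems \ref{T:model} and \ref{T:smooth} give $C^{m,\alpha}$ submanifolds $W^{cs}$ and $W^{cu}$. They are transversal at $w_*$, so near $w_*$ their intersection is a $C^{m,\alpha}$ submanifold tangent to $E^c$.

Since $\dim X_+<\infty$, $U_+(t,s)$ also exists for $t\ge s$. Gronwall's inequality in $X^{n-1}$ then shows that small solutions are determined forward in time by their initial values. Thus Theorem \ref{T:model}(2)--(3) gives (i). Theorem \ref{T:model}(4) gives (ii) and (iii), because all norms on $X_+$ are equivalent.
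\end{proof}

\begin{proof}[Proof of Theorem \ref{T:cap}]
We use two facts from \cite{SZ26}.

First, for integers $n'>\frac{d+1}3$ and $1\le r\le n'$, the map $D\CF$ is smooth from $w_*+X^{n'}$ to $\BL(X^r,X^{r-1})$ near $w_*$, and $X^r$ is the domain of the $r$-th power of $D\CF(w_*)$ \cite[Lemma 4.8]{SZ26}.

Second, take $X_+=E^u$, $X_-=E^c\oplus E^s$, and any $0<\omega_-<\omega_+<\lambda_+$. Then there are inner products $\CL_\pm$ as in (A.3), and $\Pi_+D\CF(w)\in\BL(X^0)$ is $C^1$ in $w\in w_*+X^{n-1}$. This is shown in the proofs of Theorem 3.3 and Lemma 2.6 of \cite{SZ26}, whose hypotheses on $X^0$ are supplied by Lemma 4.7 there.

These facts give (A.1), (A.3), and the smoothness required in Theorem \ref{T:NL}(2). They also give (A.2), since $E^u\subset X^n$ is finite-dimensional. The same holds for $-\CF$, which differs only by the sign of the symplectic operator. Choose $\omega_+>\lambda$ and $\omega_-<\omega_+/(m+1)$, and apply Theorem \ref{T:NL} and Lemma \ref{L:center}.
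\end{proof}

\subsection{Preliminary analysis of gravity waves}

From now on $\sigma=0$. We write $\Op(b)$ for the paradifferential operator with symbol $b(x,\xi)$. Our symbols are homogeneous and smooth in $\xi\ne0$, and bounded in $C^2$ with respect to $x$. We use the standard calculus \cite[Chapters 5--6]{Me08}. If $b,b'$ have degrees $k,k'$, then $\Op(b)$ has order $k$, and
\[
\Op(b)\Op(b')-\Op(bb'-i\p_\xi b\cdot\p_xb'),\qquad\Op(b)^*-\Op(\bar b-i\p_\xi\cdot\p_x\bar b)
\]
have orders $k+k'-2$ and $k-2$. For a function $b\in H^{r'}$, the operator $b-\Op(b)$ maps $H^r$ to $H^{r'}$ if $r>\frac{d-1}2$. All norms are controlled by the corresponding seminorms of the symbols.

We also use the following facts, for $h\in H^s$ with $\inf h>-h_0$. They are proved in the references for $\R^{d-1}$ or the torus, and the proofs apply to $\CU$.
\begin{enumerate}
\item[(G.1)] If $s>\frac{d+1}2$ and $\frac12\le r\le s$, then $G(h)$ is bounded from $\{\psi:\nabla\psi\in H^{r-1}\}$ to $H^{r-1}$ and is analytic in $h$ \cite[Chapter 3 and Appendix A]{La13}.
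\item[(G.2)] $DG(h)(\eta)\Phi=-G(h)(B\eta)-\nabla\cdot((\nabla\Phi-B\nabla h)\eta)$ \cite[Theorem 3.21]{La13}.
\item[(G.3)] Let $\ell=\big((1+|\nabla h|^2)|\xi|^2-(\nabla h\cdot\xi)^2\big)^{1/2}$. If $s>\frac d2+6$ and $1\le r\le s-3$, then $G(h)-\Op(\ell)$ is bounded on $H^r$, locally uniformly in $h$ \cite{AM09}, \cite[Section 3]{ABZ11}.
\end{enumerate}
By (G.1), for $s>\frac{d+1}2$ the map $\CF$ is analytic from $w_*+\CH^s$ to $\CH^{s-1}$, and $B$ and $V+c$ are analytic with values in $H^{s-1}$. For $s>\frac{d+3}2$, $\fa-g$ is analytic with values in $H^{s-2}$. By (G.2),
\be\label{E:lin}
\Gamma\,D\CF(w)\,\Gamma^{-1}=\CL_0(w),
\ee
where $\CL_0$ is the matrix in \eqref{E:L} with $\fa$ replaced by $g+V\cdot\nabla B$.

We quasilinearize by means of the good unknown of a derivative of $w$, as in \cite[Chapter 4]{La13}. Let $S=(1-\Delta)^2$ and
\[
\CQ=\Gamma_*S\Gamma_*^{-1}=\begin{pmatrix}S&0\\{}[S,B_*]&S\end{pmatrix}.
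\]
This is an isomorphism $\CH^s\to\CH^{s-4}$ and $Y^s\to Y^{s-4}$. For $u=w-w_*$ define
\be\label{E:chart}
v=\CQ^{-1}\Gamma(w)Su=\big(u_1,\ u_2-B_*u_1-S^{-1}((B-B_*)Su_1)\big).
\ee
For $s>\frac d2+6$ the map $u\mapsto v$ is analytic on $\CH^s$, with derivative $\Gamma_*$ at $0$. It is therefore a local diffeomorphism. By the calculus above, $v_2-(u_2-T_Bu_1)\in H^{s+1}$, so $v\in Y^s$ exactly when $w\in\CM^s$. We regard $w$ as a function of $v$ and put
\[
A^\flat(v)=\CL_*+\Op(a-a_*),\qquad a=\begin{pmatrix}-iV\cdot\xi&\ell\\-\fa&-iV\cdot\xi\end{pmatrix}.
\]

\begin{lemma}\label{L:QL}
Let $s>\frac d2+6$. In the variable $v$, system \eqref{E:WW} becomes
\[
v_t=F(v)=\hat A(v)v+f_1(v),
\]
where $\hat A:Y^s\to\BL(Y^{s+1},Y^s)$ and $f_1:Y^s\to Y^s$ are analytic near $0$, and $f_1(0)=0$, $Df_1(0)=0$. Moreover $|\hat A(v)-A^\flat(v)|_{\BL(Y^s)}\to0$ as $v\to0$ in $Y^s$.
\end{lemma}

\begin{proof}
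By \eqref{E:lin}, $\hat v=\CQ v=\Gamma Su$ satisfies
\[
\hat v_t=\CL(w)\hat v+\Gamma\CR,\qquad\CR=S\CF(w)-D\CF(w)Su.
\]
We first show that $\Gamma\CR\in Y^{s-4}$ is analytic in $v\in Y^s$. Since $\CF$ commutes with translations, the chain rule gives
\[
\CR=\CF(w)-D\CF(w)u+D\CF(w)(S-1)w_*+\sum c_{\alpha_1\dots\alpha_l}D^l\CF(w)(\p^{\alpha_1}w,\dots,\p^{\alpha_l}w).
\]
The sum is over $l\ge2$, $|\alpha_i|\ge1$, and $\sum|\alpha_i|\le4$. The first three terms, and those with all $|\alpha_i|\le2$, are analytic with values in $\CH^{s-3}$. This space is preserved by $\Gamma$ and is contained in $Y^{s-4}$.

There remain the terms $D^2\CF(w)(\p_jw,\p^\alpha w)=[\p_j,D\CF(w)]\p^\alpha w$ with $|\alpha|=3$. Put $e=\p_jB\in H^{s-2}$. By \eqref{E:lin},
\[
\Gamma[\p_j,D\CF(w)]\Gamma^{-1}=[\p_j,\CL_0]+\begin{pmatrix}-G(h)(e\,\cdot)&0\\V\cdot\nabla e-e\dv V&eG(h)\end{pmatrix}.
\]
The lower left entry of this operator is multiplication by a function in $H^{s-3}$. The other entries have order one, since $[\p_j,G(h)]=DG(h)(\p_jh)$. So it is analytic with values in $\BL(Y^{s-3},Y^{s-4})$. It is applied to
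\[
\Gamma\p^\alpha w=\Gamma\p^\alpha w_*+\begin{pmatrix}S'&0\\{}[S',B]&S'\end{pmatrix}\hat v,\qquad S'=\p^\alpha S^{-1}.
\]
Here $S'$ has order $-1$ and $[S',B]$ maps $H^{s-4}$ to $H^{s-2}$. Hence $\Gamma\p^\alpha w\in Y^{s-3}$ is analytic in $v$, and the claim follows.

Thus $F(v)=\CQ^{-1}\CL(w)\CQ v+f_0(v)$, where $f_0=\CQ^{-1}\Gamma\CR$ is analytic on $Y^s$ and $f_0(0)=0$. Since the chart has derivative $\Gamma_*$, we know that $DF(0)=\CL_*$. The stated decomposition therefore holds with
\[
\hat A(v)=\CL_*+\CQ^{-1}(\CL(w)-\CL_*)\CQ,\qquad f_1(v)=f_0(v)-Df_0(0)v.
\]

Let $b=a-a_*$. We check that $\CL(w)-\CL_*-\Op(b)$ tends to $0$ in $\BL(Y^{s-4})$. For the entries containing $V$ and $\fa$, this follows from the bound on a function minus its paraproduct. The remaining entry is $G(h)-G(h_*)-\Op(\ell-\ell_*)$. It is bounded from $H^{s-4}$ to $H^{s-4}$ by (G.3), and it is $O(|v|_{Y^s})$ from $H^{s-3}$ to $H^{s-4}$ by (G.1). By interpolation it tends to $0$ from $H^{s-7/2}$ to $H^{s-4}$.

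It remains to estimate $\CQ^{-1}\Op(b)\CQ-\Op(b)=\CQ^{-1}[\Op(b),\CQ]$. On the scale $Y^r$, the operator $\CQ-S$ has order $\frac72$, and $\Op(b)$ is a scalar operator of order $1$ plus an operator of order $\frac12$. Hence $[\Op(b),\CQ]$ has order $4$, with norm $O(|v|_{Y^s})$.
\end{proof}

The next estimate expresses the conservation of wave action at high frequencies. The role of \eqref{E:Lyap} is similar to that of the Lyapunov exponents for the Euler equations \cite{Vi96}. From here on, $|\cdot|_r$ is the norm of $Y^r$.

\begin{lemma}\label{L:E}
Fix $s_0>\frac d2+6$, $r\ge3$, and $\ep>0$. There are quadratic forms $E(v)$, equivalent to $|\cdot|_r^2$ and Lipschitz in small $v\in Y^{s_0}$, with the following property. If $|v|_{s_0}+|v_t|_{s_0}$ is small enough, then solutions of $z_t=A^\flat(v)z+\mathsf g$ satisfy
\be\label{E:E}
\Big|\frac d{dt}E(v)[z]\Big|\le\ep E(v)[z]+C|z|_{r-2}^2+C|z|_r|\mathsf g|_r.
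\ee
\end{lemma}

\begin{proof}
Let $H$ be the Hamiltonian vector field of $V\cdot\xi$, and let $\xi(t)$ be the frequency along the flow of $H_*$. Define $\log\fm(x,\xi)=T^{-1}\int_0^T\log|\xi(t)|\,dt$. The symbol $\fm$ is smooth, even, elliptic, and homogeneous of degree $1$. We have $H_*\log\fm=T^{-1}\log(|\xi(T)|/|\xi|)$. By \eqref{E:Lyap} we may fix $T$ so that $(r+\frac14)|H_*\log\fm|\le\ep/20$. Put
\[
p_1=\fm^{r+\frac14}(\fa/\ell)^{\frac14},\quad p_2=\fm^{r+\frac14}(\ell/\fa)^{\frac14},\quad\gamma=\sqrt{\fa\ell},\quad y_j=\Op(p_j)z_j.
\]
Then $p_1,p_2$ have degrees $r,r+\frac12$, and $p_1\ell=\gamma p_2$, $p_2\fa=\gamma p_1$.

The operator $\CD=\Op(iV\cdot\xi+\frac12\dv V)$ is skew-adjoint up to order $-1$. By (G.3), $\CL_*-\Op(a_*)$ equals ${\rm diag}(-\dv V_*,0)$ up to an operator which maps $Y^{r-1/2}$ to $Y^r$. The symbolic calculus gives
\begin{align*}
(\p_t+\CD)y_1&=\Op(\gamma)y_2+\Op(b_1)y_1+\cdots,&b_1&=(\p_t+H)\log p_1+\tfrac12\dv V-\dv V_*,\\
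(\p_t+\CD)y_2&=-\Op(\gamma)y_1+\Op(b_2)y_2+\cdots,&b_2&=(\p_t+H)\log p_2+\tfrac12\dv V,
\end{align*}
where the dots are $O(|z|_{r-1/2}+|\mathsf g|_r)$ in $L^2$. For the constant path $v=0$ we have $b_1+b_2=(2r+\frac12)H_*\log\fm$. Let $b_0$ be the value of $(b_1-b_2)/(2\gamma)$ for that path. It is a real symbol of degree $-\frac12$. Set
\[
E_0=\tfrac12\big(|y_1|_{L^2}^2+|y_2|_{L^2}^2\big)+(\Op(b_0)y_1,y_2).
\]
The operators $\Op(\gamma)-\Op(\gamma)^*$ and $[\CD,\Op(b_0)]$ have order $-\frac12$. Hence
\[
\frac{dE_0}{dt}=(\Op(b_1-b_0\gamma)y_1,y_1)+(\Op(b_2+b_0\gamma)y_2,y_2)+O\big(|z|_r(|z|_{r-1/2}+|\mathsf g|_r)\big).
\]
For $v=0$ both symbols equal $(r+\frac14)H_*\log\fm$. In general they differ from it by $O(|v|_{s_0}+|v_t|_{s_0})$ in the symbol seminorms. By G\aa rding's inequality, the first two terms are bounded in absolute value by $\frac\ep8|y|_{L^2}^2+C|z|_{r-1/2}^2$.

By ellipticity and interpolation, $E=E_0+C_0|z|_{r-2}^2$ is at least $\frac14|y|^2_{L^2}+c_0|z|_r^2$ for large $C_0$ and some $c_0>0$. The added term has derivative $O(|z|_{r-2}(|z|_{r-1}+|\mathsf g|_r))$. Interpolating $|z|_{r-1/2}$ between $|z|_r$ and $|z|_{r-2}$ gives \eqref{E:E}.
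\end{proof}

By the usual regularization argument \cite[Chapter 7]{Me08}, these estimates show that $A^\flat(v(t))$ generates strongly continuous evolution operators on $Y^r$ in both time directions. The same holds after adding a bounded operator which is continuous in $t$. In particular $\CL_*$ generates a group on each $Y^r$, $r\ge3$.

\subsection{Proof of Theorem \ref{T:grav}}

We remove the term $C|z|_{r-2}^2$ from \eqref{E:E} by using spectral information in the weaker norm, in the spirit of \cite{KL99}. Let $\omega>0$. Suppose that $\CL'$ generates a semigroup with growth bound less than $\omega$ on a closed subspace of $Y^{r-2}$, and put
\[
J[z]=\int_0^\infty e^{-2\omega t}|e^{t\CL'}z|_{r-2}^2\,dt,\qquad\text{so that}\qquad2J(z,\CL'z)=2\omega J[z]-|z|_{r-2}^2.
\]
Take $\ep=\omega$ in Lemma \ref{L:E} and let $L(v)=E(v)+CJ$, with $C$ from \eqref{E:E}. For solutions with values in that subspace,
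\be\label{E:Lyapform}
\frac d{dt}L(v)[z]\le2\omega L(v)[z]-\omega E(v)[z]+C'|z|_r\big(|\mathsf g|_r+|z_t-\CL'z|_{r-2}\big).
\ee
The same inequality holds with time reversed.

\begin{proof}[Proof of (1)]
Take $v=0$, $\mathsf g=0$, and $\CL'=\CL(0,0)$, the operator at the flat state. It has constant coefficients and its group grows at most linearly, so any $\omega>0$ is allowed.

The difference $\CL_*-\CL'$ is compact from $Y^r$ to $Y^{r-2}$. For the entries containing $V_*+c$ and $\fa_*-g$ this holds because these functions belong to $H^\infty(\CU)$. For $G(h_*)-G(0)=\int_0^1DG(\tau h_*)(h_*)\,d\tau$ it follows from (G.2), since multiplication by $h_*$ is compact from $H^{r-1/2}$ to $H^{r-1}$.

Let $z_k\rightharpoonup0$ in $Y^r$ with $L(0)[z_k]\le1$. Then $e^{t\CL_*}z_k\rightharpoonup0$ for each $t$. Integrating \eqref{E:Lyapform} and using dominated convergence, we obtain $\limsup L(0)[e^{\CL_*}z_k]\le e^{2\omega}$. So the essential norm of $e^{\CL_*}$ for the Hilbert norm $L(0)^{1/2}$ is at most $e^\omega$. As $\omega$ is arbitrary, the essential growth bound is at most $0$, and likewise for $-\CL_*$.

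By \cite[Corollary IV.2.11]{EN00}, the spectrum in $\{|\Re z|\ge\lambda\}$ is then a finite set of eigenvalues of finite multiplicity. The same corollary shows that the growth bound on the subspaces $E^c\oplus E^s$ (forward) and $E^c\oplus E^u$ (backward) is at most $\lambda_c$.

Where both exist, the resolvents on $Y^r$ and $Y^{r'}$ agree on the smaller space. Hence so do the Riesz projections onto $E^u$ and onto $E^s$. These have finite rank and the smaller space is dense, so their ranges do not depend on $r$. In particular they map $Y^3$ boundedly into every $Y^r$.
\end{proof}

\begin{proof}[Proof of (3)]
Let $n=m+1$ and $s_0=s-n>\frac d2+6$. Take $X^j=Y^{s_0+j}$, $X_+=E^u$, and $X_-=E^c\oplus E^s$. The spaces $X^j_\pm$ form interpolation scales, since they are cut out by the same projections at all levels. Choose $\omega_->\lambda_c$ and $\omega_+<\lambda_h$ with $\max\{\lambda,(m+\alpha)\omega_-\}<\omega_+$. Put
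\[
A_\pm(v)=\Pi_\pm A^\flat(v)\Pi_\pm,\qquad f(v)=F(v)-A(v)v.
\]
The symbol $a$ is analytic in $v\in Y^{s_0}$, so (H.1) holds. Since $\Pi_+$ is smoothing and commutes with $\CL_*$,
\be\label{E:off}
|A(v)-A^\flat(v)|_{\BL(Y^r)}\le C|v|_{s_0},\qquad r\ge4.
\ee
We have
\[
f(v)=(\hat A(v)-A(v))v+f_1(v),\qquad DF(v)-A(v)=\hat A(v)-A(v)+D\hat A(v)(\cdot)v+Df_1(v).
\]
Lemma \ref{L:QL} at the levels $s_0,\dots,s$ and \eqref{E:off} give the first bound in (H.2) and all of (H.4). The second bound in (H.2) follows from $Df(v)=DF(v)-A(v)-DA(v)(\cdot)v$.

For (H.3) on $X_-$, use \eqref{E:Lyapform} with $\CL'=\CL_*|_{X_-}$, $\omega=\omega_-$, and $r=s_0,s$. Along a $\rho$-path, a solution of $z_t=A_-(v)z$ has
\[
|\mathsf g|_r+|z_t-\CL_*z|_{r-2}\le C\rho|z|_r.
\]
For small $\rho$ this is absorbed by $-\omega E$, so $\frac d{dt}L(v)[z]\le2\omega_-L(v)[z]$. Also $L(v)=(1+O(\rho))L(0)$. Hence \eqref{E:U} holds if we use the norms $L(0)^{1/2}$ on $X^0_-$ and $X^n_-$. On the finite-dimensional space $X_+$, choose an inner product for which $\CL_*-\omega_+$ is accretive. Then \eqref{E:U} follows from $A_+(v)=\CL_*+O(\rho)$.

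The time-reversed equation is treated in the same way, and Lemma \ref{L:center} applies.
\end{proof}

\begin{proof}[Proof of (2)]
For $W^s$, take $X_-=E^s$, $X_+=E^c\oplus E^u$, and
\[
-\lambda_h<\omega_-<\mu<-\lambda<\nu<\omega_+<-\lambda_c.
\]
Hypotheses (H.1)--(H.4) hold as above, with \eqref{E:Lyapform} now applied on $X_+$ backward in time. Theorem \ref{T:model} gives $W^s$, the decay of solutions on it, and the converse statement.

A small solution on the manifold built in $Y^{s'}$, $s'>s$, decays like $e^{\mu t}$ in $Y^s$. By Theorem \ref{T:model}(4) it lies on the manifold built in $Y^s$. Both manifolds are graphs over $E^s$, so their germs coincide. Theorem \ref{T:smooth} in $Y^{s+m+1}$ then shows that the germ is $C^m$ in $Y^s$. For $W^u$ we reverse time.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:inst}]
Choose $\lambda$ with $E^u\ne\{0\}$ and fix a solution $w(t)\ne w_*$, $t\le0$, on $W^u$ near $w_*$. It is not an equilibrium, so $(h,\nabla\Phi)(0)$ is not a translate of $(h_*,\nabla\Phi_*)$. The set of translates is closed in $L^2$, so their distance $\theta_0$ is positive. For every $s$, Theorem \ref{T:grav}(2) gives $|w(-T)-w_*|_{\CH^s}\le C_se^{-\lambda T}$ for large $T$. The solution $w(\cdot-T)$ has the required properties. The last assertion is Theorem \ref{T:grav}(3) with $m=1$ and small $\alpha$.
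\end{proof}

\end{document}
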